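\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[letterpaper,margin=1.3in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\Proof}{\noindent{\bf Proof:} }
\newcommand{\Endproof}{$\Box$ \vspace{.1in}}
\newcommand{\Step}[1]{\vspace{.07in}\noindent{\em #1}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\Scal}{{\rm Scal}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cL}{{\cal L}}
\newcommand{\bv}{{\bf v}}
\newcommand{\bm}{{\bf m}}
\newcommand{\eps}{\varepsilon}

\title{Dihedral angles, scalar curvature, and the volume of hyperbolic polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center} \bf Abstract \end{center}
{\small
Let $P$ be a compact convex polytope in $\HH^n$, $n\geq 3$. We prove that $P$
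has the least volume among Riemannian polytopes of the same combinatorial type
with scalar curvature at least $-n(n-1)$, mean convex facets, and dihedral
angles no larger than those of $P$. The angles may be obtuse and $P$ need not
be simple.

It follows that, in every dimension $n\geq3$, a compact convex hyperbolic
polytope is determined by its combinatorics and its dihedral angles. This is
Stoker's conjecture, and it extends the uniqueness part of Andreev's Theorem to
all angles and all dimensions. It also follows that Schoen's volume conjecture
holds for compact hyperbolic reflection orbifolds of every dimension.
}

\begin{center} \bf R\'esum\'e \end{center}
{\small
Nous montrons qu'un polytope convexe compact de $\HH^n$ minimise le volume
parmi les polytopes riemanniens de m\^eme type combinatoire dont la courbure
scalaire est au moins $-n(n-1)$, dont les facettes sont \`a courbure moyenne
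positive ou nulle, et dont les angles di\`edres ne d\'epassent pas les siens.
Nous en d\'eduisons la conjecture de Stoker hyperbolique en toute dimension
$n\geq 3$.
}

\section{Statement of the Volume Theorem}

By Andreev's Theorem \cite{AND}, a compact polyhedron in $\HH^3$ with
non-obtuse dihedral angles is determined by its combinatorics and those angles.
In their corrected proof, Roeder, Hubbard and Dunbar \cite{RHD} stress that the
theorem depends on the angles being non-obtuse, and that it is closely tied to
the hyperbolization of orbifolds. Each remark leads to a question. Do the
angles still determine the polyhedron when they are allowed to be obtuse, or
when the dimension is larger than three? This problem goes back to Stoker
\cite{STO}. And is the hyperbolic polyhedron the optimal metric with its
angles, in the way that the hyperbolic metric is optimal on a closed
3-manifold? We answer the second question and deduce the answer to the first.

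In $\HH^3$, Rivin and Hodgson \cite{RH} proved that a compact polyhedron is
determined by its dihedral angles together with its face angles. This settles
the case of trivalent vertices. Ideal and hyperideal polyhedra are treated in
\cite{RIV,BAO}. For general compact polyhedra, Mazzeo and Montcouquiol
\cite{MM} proved infinitesimal rigidity, and Montcouquiol \cite{MON} and Weiss
\cite{WEI} proved local rigidity. Belletti \cite{BEL} showed that the global
statement in $\HH^3$ would follow from a volume conjecture for quantum
invariants. The spherical analogue is false \cite{SCH}. For the Euclidean
analogue, see \cite{WX,WIN}.

Scalar curvature entered the subject with Gromov's dihedral rigidity conjecture
\cite{GRO1}, which compares a Riemannian polytope with a Euclidean one. It was
established in successive cases by Li \cite{LI1}, Brendle \cite{BRE}, Wang, Xie
and Yu \cite{WXY}, and Bi \cite{BI}. Li \cite{LI2} has a version for hyperbolic
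domains bounded in part by horospheres. These are rigidity statements and give
no volume bound. Schoen \cite{SCO} conjectured that a closed hyperbolic
manifold minimizes volume among metrics with $\Scal\geq -n(n-1)$. For $n=3$
this follows from Perelman's work (see \cite{AST}, and \cite{KL} for Ricci flow
on orbifolds). Under a Ricci curvature bound it is a theorem of Besson,
Courtois and Gallot \cite{BCG}.

\vspace{.1in}
\noindent{\large\it Riemannian polytopes and the Volume Theorem}
\vspace{.1in}

\noindent
Throughout, $n\geq3$, and polytopes are compact and convex with non-empty
interior. Faces of codimension one are {\it facets} and faces of codimension
two are {\it ridges}. A {\it Riemannian polytope} $(K,g)$ is a polytope
$K\subset\RR^n$ with a smooth metric $g$ defined on a neighborhood of $K$.
Through the projective model, every hyperbolic polytope is one. Mean curvature
is the divergence of the outward unit normal, and $\Scal_-=\max(-\Scal,0)$.

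\begin{thm}{\bf (Volume Theorem)}\label{MAIN}
Let $P\subset\HH^n$ be a polytope and let $(K,g)$ be a Riemannian polytope
combinatorially equivalent to $P$. Suppose that
\begin{enumerate}
\item every facet of $K$ has non-negative mean curvature, and
\item at every point of every ridge, the interior dihedral angle of $(K,g)$ is
at most the corresponding angle of $P$.
\end{enumerate}
Then
$$\int_K \left(\frac{\Scal_-}{n(n-1)}\right)^{n/2} d\Vol_g\ \geq\ \Vol(P).$$
In particular, if $\Scal\geq -n(n-1)$ then $\Vol(K,g)\geq\Vol(P)$.
\end{thm}

\begin{thm}{\bf (Stoker's conjecture in $\HH^n$)}\label{STOKER}
Let $K,P\subset\HH^n$ be combinatorially equivalent polytopes, and suppose that
each dihedral angle of $K$ is at most the corresponding angle of $P$. Then
$\Vol(K)\geq\Vol(P)$, with equality only if the equivalence is induced by an
isometry. In particular, if corresponding dihedral angles are equal, then $K$
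and $P$ are congruent.
\end{thm}

The last sentence follows from the first part by exchanging $K$ and $P$.

\begin{cor}\label{COX}
Let $W$ be a cocompact discrete reflection group of $\HH^n$ with fundamental
polytope $P$. Every $W$-invariant metric $g$ with $\Scal\geq-n(n-1)$ satisfies
$\Vol(P,g)\geq\Vol(P)$.
\end{cor}

\Proof The mirrors are totally geodesic for $g$, and the group forces the
dihedral angles of $(P,g)$ to equal those of $P$. \Endproof

For example, any metric on the 120-cell with $\Scal\geq-12$, mean convex facets
and non-obtuse angles has volume at least $34\pi^2/3$, the volume of the
right-angled hyperbolic 120-cell.

Three things are not done here. We do not describe which obtuse angle
assignments are realized. We treat equality in Theorem \ref{MAIN} only for
hyperbolic $K$. And we do not prove Schoen's conjecture for arbitrary closed
manifolds.

\section{Setup of the Proof}\label{SETUP}

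Let $E^{n,1}$ be Minkowski space, with $\HH^n$ the upper sheet of
$\langle x,x\rangle=-1$. Let $Q\subset\HH^n$ be a polytope and $F$ a proper
face. The unit vectors $\bv$ such that $\langle\bv,\cdot\rangle$ is
non-positive on $Q$ and zero on $F$ form a convex spherical polytope
$\sigma_F$. Its vertices are the outward normals of the facets containing $F$.
The union $Y_Q$ of these cells, with its path metric, is the {\it polar dual}
of $Q$. We use the following theorem.

\begin{thm}{\bf (Charney--Davis \cite{CD}; for $n=3$, \cite{RH})}\label{CAT}
The polar dual of a hyperbolic polytope is a {\rm CAT(1)} space.
\end{thm}

Hence the Euclidean cone $X_Q\subset E^{n,1}$ over $Y_Q$ is CAT(0)
\cite[II.3.14]{BH}. It is bi-Lipschitz to $\RR^n$ by projection. We write $|v|$
for the distance from $v\in X_Q$ to the apex.

For $s>0$ put $\kappa=\sqrt{1+s^2}$, and let $X^k_s$ be the cone over the round
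sphere of radius $\kappa$. This is $\RR^k$ with the metric
$dR^2+\kappa^2R^2d\omega^2$ in polar coordinates. The cone dual to a hyperbolic
ball of radius $\rho$ is $X^n_{\sinh\rho}$.

For a linear map $A$ between Euclidean spaces, $\|A\|$ denotes the sum of its
singular values. This norm is at least the sum of the norms of the diagonal
blocks of $A$. Let $\Phi$ be a Lipschitz map from a Riemannian manifold to one
of our cones. At almost every point, $d\Phi$ takes values in a Euclidean space
(for $X_Q$, the span of the open cell containing $\Phi$), and $|d\Phi(e)|$ is
the metric speed of $\Phi$ in the direction $e$. So $\|d\Phi\|$ is defined
almost everywhere, and it does not increase when $\Phi$ is followed by a
1-Lipschitz map.

A {\it potential} with values in a cone $X$ consists of a relatively compact
open subset $N$ of an oriented Riemannian manifold of dimension $\dim X$, and a
locally Lipschitz map $\Phi:N\to X$ such that
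\begin{itemize}
\item $\Phi$ is proper and has non-zero degree, and
\item the essential upper limit of $\|d\Phi\|/|\Phi|^2$ at infinity is less
than $1/4$.
\end{itemize}
To it we attach the operator
$$\cL_\Phi=-4\Delta+\Scal+|\Phi|^2-2\|d\Phi\|.$$
Inequalities between operators refer to their quadratic forms on compactly
supported functions. One should picture $\Phi$ as the Gauss map of a thickened
boundary. Terms like $|\Phi|^2-2\|d\Phi\|$ are familiar from $\mu$-bubbles
\cite{GRO2} and from Callias operators \cite{CZ}.

For $\dim X=n$, the {\it cost} of $X$ is
$$c(X)=\inf\int_N\left(\frac{V}{n(n-1)}\right)^{n/2}.$$
The infimum is over all potentials with values in $X$ and all bounded
continuous $V\geq0$ with $\cL_\Phi+V\geq0$. We write $c(Q)$ for $c(X_Q)$.

We will often work with weights. Put $S(w)=\Scal-2\Delta w-|\nabla w|^2$. For
compactly supported $u$,
\begin{equation}\label{WEIGHT}
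\int 4|\nabla(e^{w/2}u)|^2+\Scal\, e^wu^2=\int e^w\left(4|\nabla u|^2+S(w)u^2\right).
\end{equation}
So $\cL_\Phi+V\geq0$ as soon as some $w$ satisfies
\begin{equation}\label{POINT}
S(w)+|\Phi|^2-2\|d\Phi\|+V\geq0 .
\end{equation}
Conversely, suppose $\cL_\Phi+V\geq0$ and $N$ has no compact component. Then
the equation $(\cL_\Phi+V)e^{w/2}=0$ has a positive solution, a normalized
limit of first Dirichlet eigenfunctions. It gives equality in (\ref{POINT}),
with $w\in W^{2,p}_{loc}$ for all $p<\infty$.

The proof rests on three propositions. We denote by $|B^k|$ the volume of the
Euclidean unit $k$-ball.

\begin{prop}\label{CUT}
If a hyperplane containing no vertex of $Q$ cuts it into polytopes $Q_1$ and
$Q_2$, then $c(Q)\geq c(Q_1)+c(Q_2)$.
\end{prop}

\begin{prop}\label{BALL}
$c(X^n_s)\geq|B^n|\,(s/\kappa)^n$.
\end{prop}

In the third proposition, $(K,g)$ is a Riemannian polytope combinatorially
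equivalent to $P$. Its facets $F_i$ have outward unit normals $\nu_i$ and mean
curvatures $H_i$, and the corresponding outward normals of $P$ are $\bv_i$. We
use the same letter for corresponding faces of $K$ and $P$.

For use in Section \ref{SEC_EQ} we allow one modification. Let $E\subset F_1$
be a face of codimension three. We may replace $\bv_1$ by a smooth map
$F_1\to\sigma_E$ that equals $\bv_1$ outside a compact set meeting only faces
that contain $E$.

\begin{prop}\label{START}
Suppose that $\langle\bv_i,\bv_j\rangle\geq g(\nu_i,\nu_j)$ along every ridge
$F_i\cap F_j$. Let $V\geq0$ be continuous on $K$, and suppose that for all
$u\in H^1(K)$
\begin{equation}\label{FORM}
\int_K4|\nabla u|^2+(\Scal+V)u^2+2\sum_i\int_{F_i}\left(H_i-\|d\bv_i\|\right)u^2\ \geq\ 0.
\end{equation}
Then $c(P)\leq\int_K\left(V/(n(n-1))\right)^{n/2}$.
\end{prop}

These are proved in Sections \ref{SEC_CUT}, \ref{SEC_BALL} and \ref{SEC_START}.
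The first two combine as follows, in the spirit of the localization method of
\cite{LS}.

\begin{thm}\label{COST}
For every polytope $P\subset\HH^n$, $c(P)\geq\Vol(P)$.
\end{thm}

\noindent{\bf Proof, assuming Propositions \ref{CUT} and \ref{BALL}:}
In coordinates, $X_Q$ is the graph of the support function of $Q$ in the
projective model. Suppose that $Q$ tends to a ball of radius $\rho$ centered at
the origin. Then the gradients of these convex functions converge uniformly. So
for any $\rho'<\rho$, radial projection is eventually a 1-Lipschitz
homeomorphism from $Y_Q$ to the sphere of radius $\cosh\rho'$. Composing
potentials with the cone on this map gives $c(Q)\geq|B^n|\tanh^n\rho'$.
Therefore, given $\eps>0$, every polytope that approximates a sufficiently
small ball sufficiently well has $c(Q)\geq(1-\eps)\Vol(Q)$. Call such polytopes
{\it round}.

Let $\lambda$ be the infimum of $c(Q)/\Vol(Q)$ over polytopes $Q\subset P$. Cut
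any such $Q$ along a fine cubical grid in the projective model. From each
complete cube, carve out a round polytope by further cuts. Each cut can be
moved slightly so as to miss all vertices. We obtain finitely many polytopes,
and the round ones fill at least a fraction $\theta>0$ of $\Vol(Q)$, where
$\theta$ depends only on $P$. If $\lambda<1-\eps$, Proposition \ref{CUT} gives
$\lambda\geq\theta(1-\eps)+(1-\theta)\lambda>\lambda$, which is absurd.
\Endproof

Theorem \ref{MAIN} follows from Theorem \ref{COST} and Proposition \ref{START},
with constant $\bv_i$ and $V=\Scal_-$. Theorem \ref{STOKER} is proved in
Section \ref{SEC_EQ}.

\section{The cost is superadditive.}\label{SEC_CUT}

We need one geometric lemma and one lemma of linear algebra.

\begin{lem}\label{MAPS}
In the situation of Proposition \ref{CUT} there are maps
$A_i:X_Q\times[0,\infty)\to X_{Q_i}$, $i=1,2$, and a Lipschitz function $b$ on
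$X_Q$ with $|b(v)|\leq|v|$, such that:

\noindent (a) $A_i$ is 1-Lipschitz in each variable, and $A_i(\cdot,0)$
preserves norms and has degree one;

\noindent (b) $|A_1(v,a)|^2\geq|v|^2+2ab(v)+a^2$ and
$|A_2(v,a)|^2\geq|v|^2-2ab(v)+a^2$.
\end{lem}

\Proof
Let $\bm_1=-\bm_2$ be the outward normals of the new facets of $Q_1$ and $Q_2$.
Let $Y^i\subset Y_Q$ be the union of the cells of those vertices of $Q$ that
lie in $Q_i$, and let $Y^0=Y^1\cap Y^2$.

Let $Y'$ be the polar dual of the section $Q_1\cap Q_2$ within its hyperplane,
and let $W$ be the spherical suspension of $Y'$ with poles $\bm_1,\bm_2$. Then
$Y^0\subset W$, and $Y^0$ meets each meridian once, away from the poles. It
divides $W$ into two caps $C_1\ni\bm_1$ and $C_2\ni\bm_2$. Listing the normal
cones at the vertices of $Q_i$ gives $Y_{Q_i}=Y^i\cup C_i$, glued along $Y^0$.

The space of directions of $Y_{Q_2}$ at $\bm_2$ is $Y'$. Define
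$\log:Y_{Q_2}\to W$ as follows. A point at distance $\beta<\pi$ from $\bm_2$
goes to the point at distance $\beta$ from $\bm_2$ on the meridian with the
same initial direction. All other points go to $\bm_1$. By Theorem \ref{CAT},
angles at $\bm_2$ are at most their spherical comparison angles, so $\log$ does
not increase lengths. A geodesic from $\bm_2$ follows a meridian until it
reaches $Y^0$, and these meridian segments are minimizing. Hence $\log$ fixes
$C_2$ and maps $Y^2$ into $C_1$.

Let $\pi_1:Y_Q\to Y_{Q_1}$ be the identity on $Y^1$ and $\log$ on $Y^2$. It is
1-Lipschitz and has degree one. Define $\pi_2$ symmetrically, and put
$\beta_i=\min(\pi,\dist(\pi_i(\cdot),\bm_i))$. On $Y^2$, the point $\pi_1(v)$
is joined to $\bm_1$ by a meridian segment of length $\pi-\beta_2(v)$ in $C_1$.
The same holds on $Y^1$ with the indices exchanged. So $\beta_1+\beta_2\leq\pi$
everywhere.

Extend $\pi_i$ to the cones. Let $A_i(v,a)$ be the point at distance $a$ from
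$\pi_i(v)$ on the geodesic ray asymptotic to $\RR_+\bm_i$. In a CAT(0) space
the distance between asymptotic rays does not increase, which proves (a). The
ray lies in a flat sector, or passes through the apex if $\beta_i=\pi$. So
$|A_i(v,a)|^2=|v|^2+2a|v|\cos\beta_i+a^2$. Take $b=|v|\cos\beta_1$.
\Endproof

\begin{lem}\label{TRACE}
Let $A,B$ be linear maps and $\xi$ a linear form on a Euclidean space. If
$|Ae|\leq|Be|+|\xi(e)|$ for all $e$, then $\|A\|\leq\|B\|+|\xi|$.
\end{lem}

\Proof
Replacing $B$ by $(B^*B+\eps)^{1/2}$, we may assume that $B$ is invertible. Put
$C=AB^{-1}$ and write $\xi B^{-1}=t\langle e_0,\cdot\rangle$ with $|e_0|=1$ and
$t\geq0$. The restriction $C'$ of $C$ to $e_0^\perp$ is a contraction. Let
$D=(I-C'C'^*)^{1/2}$. For every unit vector $z$,
$$\langle z,Ce_0\rangle\leq t+\inf_{u\perp e_0}\left(\sqrt{1+|u|^2}-\langle z,C'u\rangle\right)=t+|Dz| .$$
Comparing support functions, $Ce_0=Dp+ty$ with $|p|,|y|\leq1$. The map
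$C_0=C-ty\langle e_0,\cdot\rangle$ satisfies $C_0C_0^*\leq D^2+C'C'^*=I$, and
$A=C_0B+y\,\xi$.
\Endproof

\noindent{\bf Proof of Proposition \ref{CUT}:}
Let $(N,\Phi)$ be a potential with values in $X_Q$ and let $\cL_\Phi+V\geq0$.
Compact components of $N$ have degree zero, so we discard them. Choose $w$ with
equality in (\ref{POINT}). We write $b$ for $b(\Phi)$ and
$\Delta_w=\Delta+\langle\nabla w,\nabla\cdot\rangle$.

The cut will be a diffuse interface of Allen--Cahn type. Fix $\Lambda\geq1$.
For a function $\sigma$ with values in $[0,1]$, put
$$\sigma_1=\sigma,\quad\sigma_2=1-\sigma,\quad a_i=\Lambda(1-\sigma_i),\quad\Phi_i=A_i(\Phi,a_i).$$
By the two lemmas, $\|d\Phi_i\|\leq\|d\Phi\|+\Lambda|\nabla\sigma|$ and
$\cL_{\Phi_i}\geq\cL_\Phi+W_i$, where
$$W_1=2a_1b+a_1^2-2\Lambda|\nabla\sigma|,\qquad W_2=-2a_2b+a_2^2-2\Lambda|\nabla\sigma| .$$
If $0<\sigma<1$, set
$$D_i=S(w+\log\sigma_i)-S(w)+W_i=-2\frac{\Delta_w\sigma_i}{\sigma_i}+\frac{|\nabla\sigma|^2}{\sigma_i^2}+W_i .$$
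With $q=\sigma(1-\sigma)$, direct computation gives
\begin{align}
\sigma D_1+(1-\sigma)D_2&=\left(|\nabla\sigma|/\sqrt q-\Lambda\sqrt q\right)^2\geq0,\label{SUM}\\
D_1-D_2&=-\frac{2\Delta_w\sigma}{q}+(1-2\sigma)\left(\frac{|\nabla\sigma|^2}{q^2}+\Lambda^2\right)+2\Lambda b.\label{DIFF}
\end{align}

Let $V_0=\sup V$ and $0<\delta<1/2$. Choose a smooth function $J$ on $[0,1]$
with $|J'|\leq2V_0$, such that $J'=2V_0$ on $[0,\delta]$ and $J'=-2V_0$ on
$[1-\delta,1]$. By (\ref{DIFF}), the equation $D_1-D_2=J'(\sigma)$ is the
Euler--Lagrange equation of
$$\int e^w\left(\frac{|\nabla\sigma|^2}{q}+\Lambda^2q+2\Lambda b\sigma-J(\sigma)\right).$$
Under the substitution $\sigma=\sin^2\vartheta$ the first term becomes
$4|\nabla\vartheta|^2$. Minimize on each member of an exhaustion of $N$ by
smooth compact domains, with boundary value $\vartheta=\pi/4$. By reflection
the minimizer may be taken with values in $[0,\pi/2]$. It solves a semilinear
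elliptic equation, and $0<\sigma<1$ by the strong maximum principle.

Now (\ref{SUM}) gives $D_1\geq(1-\sigma)J'(\sigma)$ and
$D_2\geq-\sigma J'(\sigma)$. Using the weights $w+\log\sigma_i$, we obtain
$\cL_\Phi+W_i+V_i\geq0$ on the domain, where
$$V_1=\left(V-(1-\sigma)J'(\sigma)\right)_+,\qquad V_2=\left(V+\sigma J'(\sigma)\right)_+ .$$
A subsequence of the minimizers converges in $C^1_{loc}$, and these operator
inequalities pass to the limit. So we have $\sigma:N\to[0,1]$ with
$\cL_{\Phi_i}+V_i\geq0$ on $N$.

\Step{We check that $\Phi_i$ is a potential.}
We have $\big||\Phi_i|-|\Phi|\big|\leq\Lambda$. So $\Phi_i$ is proper, and it
is properly homotopic to $A_i(\Phi,0)$. Let $x$ be a point where $R=|\Phi(x)|$
is large. Near infinity $|\nabla(1/|\Phi|)|\leq1/4$, so the ball of radius
$1/R$ about $x$ is relatively compact in $N$, and $|\Phi|$ is comparable to $R$
on it. The Harnack inequality and interior estimates on this ball give
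$|\nabla w|=O(R)$, and then $|\nabla\vartheta|=O(R)$. Hence
$\|d\Phi_i\|\leq\|d\Phi\|+o(|\Phi|^2)$, as required.

\Step{It remains to compare the costs.}
Where $\sigma\leq\delta$ we have $V_1=0$ and $V_2\leq V+2\delta V_0$. The
symmetric statement holds where $\sigma\geq1-\delta$, and everywhere
$V_i\leq3V_0$. So it is enough to show that the volume of
$\{\delta<\sigma<1-\delta\}$ tends to zero as $\Lambda\to\infty$, and then to
let $\delta\to0$.

Since $N$ has finite volume, we need only do this inside a fixed smooth compact
domain $N_0$. Compare each minimizer $\vartheta$ with
$\min(\vartheta,\Lambda\,\dist(\cdot,N_0))$. The two differ only on $N_0$ and
on a layer of volume $O(1/\Lambda)$. Where they differ, the competitor has
energy density $O(\Lambda)$ on $N_0$ and $O(\Lambda^2)$ on the layer. Hence
$\int_{N_0}\Lambda^2q=O(\Lambda)$, which proves the claim.
\Endproof

\section{The cost of a small ball is asymptotically at least its volume.}\label{SEC_BALL}

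We prove Proposition \ref{BALL} by the dimension descent of Schoen and Yau
\cite{SY1}, using Gromov's $\mu$-bubbles \cite{GRO2}. At each stage we use a
whole nested family of hypersurfaces and record the speed at which it moves.
The product of these speeds is a Jacobian, as in Knothe's rearrangement
\cite{KNO}. In dimensions above seven the hypersurfaces may be singular. We
shield the singular set by a variant of the methods of \cite{SY2,LUY,BW}, with
a full proof.

For a Lipschitz function $\mu\geq0$ put
$$\Psi_s(\mu)=\sup_{|e|\leq s}\left(2\langle e,\nabla\mu\rangle-|e|^2\mu^2\right),$$
where $e$ ranges over tangent vectors. Note that
$\Psi_s(\mu+\mu')\leq\Psi_s(\mu)+\Psi_s(\mu')$. Proposition \ref{BALL} is the
case $k=n$ of the following statement.

\begin{prop}\label{DESCENT}
Let $0\leq k\leq n$ and let $(N,\Phi)$ be a potential with values in $X^k_s$.
Let $\mu_1,\dots,\mu_{n-k}$ be locally Lipschitz functions on $N$, bounded
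between positive constants, with sum $\mu$. Put
$${\cal B}=2s|\Phi|\mu+\Psi_s(\mu)+2\sum_{i<j}\mu_i\mu_j .$$
If $V\geq0$ is bounded and continuous and $\cL_\Phi-{\cal B}+V\geq0$, then
$$\int_Nf\ \geq\ |B^k|\,(s/\kappa)^k,\qquad\mbox{where}\quad
f=\frac{1}{\mu_1\cdots\mu_{n-k}}\left(\frac V{n(n-1)}\right)^{n/2}.$$
\end{prop}

We first describe the slicing of the sphere of radius $\kappa$. Its metric is
$dt^2+y(t)^2d\omega'^2$, where $y(t)=\kappa\sin(t/\kappa)$,
$t\in[0,\kappa\pi]$ and $\omega'\in S^{k-2}$. For $|\tau|<s$ put
$s'=\sqrt{s^2-\tau^2}$ and $\kappa'=\sqrt{1+s'^2}$.

\begin{lem}\label{STURM}
There is a smooth function $\gamma:(-s,s)\to(0,(\kappa-1)\pi)$ with
$d\gamma/d\tau\geq s'/\kappa$, such that $\kappa'\sin(t-\gamma)\leq y(t)$ for
$\gamma\leq t\leq\gamma+\pi$.
\end{lem}

\Proof
Define $t_0$ by $\tau=-s\cos(t_0/\kappa)$. Then $d\tau/dt_0=s'/\kappa$ and
$y(t_0)^2+y'(t_0)^2=\kappa'^2$. So there is $\gamma$ with
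$t_0-\gamma\in(0,\pi)$ such that $z(t)=\kappa'\sin(t-\gamma)$ is tangent to $y$
at $t_0$. Differentiating $\tan(t_0-\gamma)=y(t_0)/y'(t_0)$ gives
$d\gamma/dt_0=s'^2/\kappa'^2$. Thus $\gamma$ increases from $0$ to
$(\kappa-1)\pi$, and $d\gamma/d\tau=\kappa s'/\kappa'^2\geq s'/\kappa$. Finally
$(y-z)''+(y-z)\geq0$ on $[0,\kappa\pi]$, so $y\geq z$ within distance $\pi$ of
$t_0$.
\Endproof

\noindent{\bf Proof of Proposition \ref{DESCENT}:}
We use induction on $k$. If $k=0$, then $N$ is a non-empty finite set and
$$V\geq2\sum_{i<j}\mu_i\mu_j\geq n(n-1)(\mu_1\cdots\mu_n)^{2/n},$$
so $f\geq1$. Now let $k\geq1$. Fix $\eps>0$ and a compact interval
$I\subset(-s,s)$. We write $R=|\Phi|$.

\Step{Step 1: Making room near infinity.}
Let $\lambda(R)\geq1$ be non-decreasing. Replacing $\Phi$ by $\lambda(R)\Phi$
increases $\cL_\Phi-{\cal B}$ by at least
\begin{equation}\label{AMP}
(\lambda^2-1)R^2-2(\lambda-1)\left(\|d\Phi\|+sR\mu\right)-2R\lambda'|\nabla R| .
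\end{equation}
Choose $R_1$ so that $\|d\Phi\|\leq R^2/4$ and $s\mu\leq R/4$ where
$R\geq R_1$. Take $\lambda=1+\eps(R-R_1)_+/R_1^3$. For $R\geq R_1$,
(\ref{AMP}) is then at least
$$(\lambda-1)^2R^2+\eps R^2(R/2-R_1)/R_1^3\ \geq\ (\lambda-1)^2R^2-2\eps .$$
After this replacement, $\|d\Phi\|=o(R^2)$ at infinity. Moreover
$\cL_\Phi-{\cal B}+V_1\geq0$ for a continuous $V_1\leq V+2\eps$ that is at most
$-R^2/5$ near infinity. Choose $R_0\geq10$ so large that where $R\geq R_0/2$
this bound on $V_1$ holds and $\|d\Phi\|+sR\mu\leq\eta_0R^2$. Here $\eta_0$ is
a small constant depending only on $n$ and $s$.

\Step{Step 2: Smoothing.}
Work on a smooth compact domain containing $\{R\leq7R_0\}$. Mollify the $\mu_i$
and $\Phi$, the latter as a map to $\RR^k$. Then replace the length $R$ of
$\Phi$ by $\zeta(R)$, where $\zeta$ is smooth, $0\leq\zeta'\leq2$, $\zeta$
vanishes near $0$, and $\zeta(R)=R$ outside a small interval. Now $R$ and
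$\Phi$ are smooth, and $\|d\Phi\|$ is continuous.

As the approximation improves, the zeroth order part of $\cL_\Phi-{\cal B}$
converges boundedly almost everywhere. (On the original zero set of $\Phi$ we
use that $d\Phi=0$ almost everywhere.) So the first Dirichlet eigenvalue
converges. Approximate the zeroth order part uniformly by a smooth function and
take the first eigenfunction. With $r=R/R_0$, this gives a smooth $w$ on the
compact set $\{r\leq6\}$ such that
\begin{equation}\label{AMBIENT}
S(w)+|\Phi|^2-2\|d\Phi\|\geq{\cal B}-V_2 .
\end{equation}
Here $V_2\leq V+3\eps$, and $V_2\leq-R^2/6$ where $r\geq1$. The bound involving
$\eta_0$ persists up to a constant factor.

Let $f^+>0$ be defined like $f$, from $V+4\eps$ and the smoothed $\mu_i$. We
may assume that $\int_{\{r\leq 6\}} f^+$ exceeds $\int_N f$ by an amount that
tends to zero with $\eps$. The functions $r$ and $w$ are fixed from now on.

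\Step{Step 3: Making $\Phi$ large on a shell.}
We now choose constants $M$, $T$, $\eta$, $\eta'$, in this order. The first two
are large and the last two are small.

Multiply $\Phi$ by a smooth non-decreasing $\lambda(r)$ that equals $1$ for
$r\leq2$ and $T$ for $r\geq3$. We can arrange $\lambda'\leq C\lambda^{3/2}$
with $C$ independent of $T$. Then (\ref{AMP}) is at least
$(\lambda^2-1)R^2-C\eta_0\lambda^2R^2$. So (\ref{AMBIENT}) holds for the new
$\Phi$, with a new $V_2\leq V+3\eps$ that satisfies $V_2\leq-|\Phi|^2/10$ where
$r\geq1$. From here on $R$ is the length of the new $\Phi$.

\Step{Step 4: A nested family of hypersurfaces.}
Let $\chi$ be the mollification at scale $\eta'$ of
$u\mapsto\min(\pi,\max(0,u))$. Write $\Phi=(R,t,\omega')$. For $\tau\in I$ put
$$\beta=\chi(t-\gamma(\tau)),\qquad b=R\cos\beta,\qquad
\Phi'=R\sin\beta\cdot\omega'\in X^{k-1}_{s'} .$$
(If $k=1$, take $b=\Phi$ and $\Phi'=0$.) These maps are smooth, and
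$b^2+|\Phi'|^2=R^2$. Also $d\Phi'=0$ wherever $\Phi'=0$.

The metric of $\RR\times X_{s'}^{k-1}$ is
$dR^2+R^2(d\beta^2+\kappa'^2\sin^2\beta\,d\omega'^2)$. So Lemma \ref{STURM}
gives
\begin{equation}\label{SHORT}
\|d(b,\Phi')\|\leq(1+O(\eta'))\|d\Phi\| .
\end{equation}
Put $h_\tau=b+\tau(\mu+\eta)$. Where $\chi'\neq1$ we have $\sin\beta\leq\eta'$.
So, for $\eta'$ small enough,
\begin{equation}\label{SOURCE}
\partial_\tau h_\tau>s'|\Phi'|/\kappa+\mu .
\end{equation}

Let $U_\tau$ minimize
$$\int_{\partial^*U}e^w-\int_Uh_\tau e^w$$
among sets of finite perimeter in the open set $\{r<6\}$, with no boundary
condition. We use the interior regularity theory \cite{MAG,MOR}. The boundary
of $U_\tau$ is a smooth hypersurface $\Sigma$ with $H+\partial_\nu w=h_\tau$,
together with a closed singular set of Hausdorff dimension at most $k-8$.
Moreover $L^1$ convergence of minimizers implies smooth convergence on compact
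subsets of $\Sigma$.

Three facts follow by comparison.
\begin{itemize}
\item[(i)] The sets $U_\tau$ increase with $\tau$. This is because $h_\tau$ is
strictly increasing and perimeter is submodular.
\item[(ii)] The area of $\Sigma\cap\{r\leq1\}$ is bounded independently of
$M,T,\eta,\eta'$ and $\tau$, because $h_\tau$ is so bounded on $\{r\leq2\}$.
\item[(iii)] For $T$ large, on the shell $\{4\leq r\leq5\}$ the set $U_\tau$
contains a neighborhood of $\{\beta\leq\pi/6\}$ and misses a neighborhood of
$\{\beta\geq5\pi/6\}$.
\end{itemize}
For (iii), each point of the first set is the center of a small ball $B$ of
fixed radius on which $h_\tau\geq cT$ with $c>0$ fixed. By the divergence
theorem, adding $B$ to $U_\tau$ increases the weighted perimeter by at most
$C\Vol(B\setminus U_\tau)$. So $B\subset U_\tau$ when $T$ is large. The second
set is treated in the same way. (If $k=1$, the two sets are $\{\Phi>0\}$ and
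$\{\Phi<0\}$.)

The function $m(\tau)=\int_{U_\tau}f^+$ is monotone. Fix a point $\tau$ where
it is differentiable. As $\delta\downarrow0$, $\partial U_{\tau+\delta}$ is
locally a normal graph over $\Sigma$ of a function $u_\delta\geq0$. This
function solves a linear elliptic equation with right side
$\delta(\partial_\tau h_\tau+o(1))$. Since $f^+>0$, the quotients
$u_\delta/\delta$ are locally bounded in $L^1$, and hence locally bounded by
the Harnack inequality. A subsequence converges to a smooth $\varphi\geq0$ with
\begin{equation}\label{FATOU}
\int_\Sigma f^+\varphi\leq m'(\tau)
\end{equation}
and
$$-\Delta_\Sigma\varphi-\langle\nabla w,\nabla\varphi\rangle-\left(|A|^2+{\rm Ric}(\nu,\nu)-\nabla^2w(\nu,\nu)+\partial_\nu h_\tau\right)\varphi=\partial_\tau h_\tau .$$
Here $A$ is the second fundamental form of $\Sigma$. The right side is
positive, so $\varphi>0$.

\Step{Step 5: The inequality descends to $\Sigma$.}
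Put $w'=w+\log\varphi$. Combine the last equation with the Gauss equation and
with $\Delta w=\Delta_\Sigma w+H\partial_\nu w+\nabla^2w(\nu,\nu)$. The result
is
\begin{equation}\label{GAUSS}
S_\Sigma(w')=S(w)+h_\tau^2+2\partial_\nu h_\tau+|A|^2+|\nabla\log\varphi|^2+\frac{2\partial_\tau h_\tau}{\varphi}.
\end{equation}
Define the new function
$$\mu_*=\mu_{n-k+1}=\min\left(\frac1{\kappa\varphi},\,M\right).$$
We have the following five inequalities:
\begin{align*}
|\partial_\nu b|+\|d_\Sigma\Phi'\|&\leq(1+O(\eta'))\|d\Phi\|,\\
sR+\tau b&\geq s'|\Phi'|,\\
\Psi_s(\mu)+2\tau\partial_\nu\mu+\tau^2\mu^2&\geq\Psi_{s'}(\mu|_\Sigma),\\
\partial_\tau h_\tau/\varphi&\geq\mu_*\left(s'|\Phi'|+\mu\right),\\
|\nabla\log\varphi|^2&\geq\Psi_{s'}(\mu_*)+\left(|\nabla\log\varphi|-sM\right)_+^2 .
\end{align*}
The first comes from (\ref{SHORT}), by taking diagonal blocks. The second is
the Cauchy--Schwarz inequality. For the third, use vectors $e=-\tau\nu+e'$ with
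$e'$ tangent to $\Sigma$ and $|e'|\leq s'$. The fourth is (\ref{SOURCE}). The
fifth holds because $|\nabla\mu_*|\leq\mu_*|\nabla\log\varphi|$ and
$|e|\mu_*\leq sM$.

Let ${\cal B}'$ be formed on $\Sigma$ from $s'$, $\Phi'$ and
$\mu_1,\dots,\mu_{n-k+1}$. Expand $h_\tau^2$ and $\partial_\nu h_\tau$ in
(\ref{GAUSS}), and use (\ref{AMBIENT}) and the five inequalities. For $\eta$
and $\eta'$ small, we obtain
\begin{equation}\label{LEAF}
S_\Sigma(w')+|\Phi'|^2-2\|d_\Sigma\Phi'\|\ \geq\ {\cal B}'-V_2-\eps/3+\left(|\nabla\log\varphi|-sM\right)_+^2 .
\end{equation}

\Step{Step 6: The degree descends to $\Sigma$.}
If $k=1$, then (iii) and the non-vanishing of the degree show that
$N'=\Sigma\cap\{r<4\}$ is a non-empty finite set, and we pass to Step 8.
Suppose that $k\geq2$.

Let $\Sigma_0$ be the part of the singular set in $\{r\leq5\}$. It is compact
and $\Phi'(\Sigma_0)$ has measure zero. Add to $\Phi'$ a small constant vector
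so that it does not vanish on $\Sigma_0$. Since $d\Phi'$ vanished on the zero
set of $\Phi'$, this changes $\|d_\Sigma\Phi'\|$ by a uniformly small amount.
So (\ref{LEAF}) remains true with $2\eps/3$ in place of $\eps/3$. By (iii),
$\Phi'$ also has no zero on $\Sigma\cap\{4\leq r\leq5\}$.

Let $\alpha$ be a $(k-1)$-form of integral one on $\RR^{k-1}$, supported very
near $0$. Let $\Gamma=\{r=r_1\}$ be a regular level with $4<r_1<5$. By Stokes'
theorem,
$$\int_{\Sigma\cap\{r<r_1\}}\Phi'^*\alpha=\pm\int_{U_\tau\cap\Gamma}\Phi'^*\alpha .$$
On $\Gamma$, the form $\Phi'^*\alpha$ is supported where $\beta<\pi/6$ or
$\beta>5\pi/6$. By (iii), only the first region contributes. The map
$(t,\omega')\mapsto\sin\beta\cdot\omega'$ has degree $\pm1$ on the polar cap
$\{\beta\leq\pi/6\}$ of the sphere. So the right side is $\pm\deg\Phi$. Thus
$\Phi'$ has a compact zero set in $\Sigma\cap\{r<5\}$, with non-zero degree.

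\Step{Step 7: Making $\Phi'$ proper.}
Let $\omega''=\Phi'/|\Phi'|$. Let $Z\geq0$ be supported where $\Phi'\neq0$.
Replacing $\Phi'$ by $\Phi'+Z\omega''$ increases the left side of (\ref{LEAF}),
minus ${\cal B}'$, by at least
\begin{equation}\label{SHIELD}
Z^2-2|\nabla Z|-2Z\Theta,\qquad\Theta=\|d\omega''\|+s(\mu+\mu_*).
\end{equation}
We take $Z=Z_1+Z_2$. It is enough to estimate (\ref{SHIELD}) for each summand.

Let $Z_1$ be a fixed smooth function of $r$ that vanishes for $r\leq4$ and
equals $(5-r)^{-2}$ near $r=5$. By (iii), $\Theta$ is bounded on
$\Sigma\cap\{4\leq r\leq5\}$ independently of $T$. So (\ref{SHIELD}) is at
least $-C$ for $Z_1$, with $C$ independent of $T$. For $T$ large this is
absorbed by $-V_2\geq T^2R_0^2$.

If $\Sigma_0$ is empty, take $Z_2=0$. Otherwise $k\geq8$. Fix a neighborhood
$O$ of $\Sigma_0$ on which $\Phi'\neq0$ and $\Theta$ is bounded. Cover
$\Sigma_0$ by finitely many ambient balls $B(x_j,\delta_j)$ with
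$x_j\in\Sigma_0$ and $\sum\delta_j^{k-7}$ as small as we please. Put
$$G=1+\sum_j\delta_j^{k-7}\psi(\dist(\cdot,x_j)).$$
Here $\psi\geq0$ is a fixed smooth function on $(0,\infty)$ that equals
$d^{4-k}$ near $d=0$ and vanishes beyond a small radius.

The hypersurface $\Sigma$ has dimension $k-1$ and bounded mean curvature. So
for the ambient distance $d$ to a point,
$$\Delta_\Sigma d^{4-k}\leq-(k-4)d^{2-k}+O(d^{3-k}).$$
Therefore, for any given $C_0$ and $C_1$, a sufficiently fine cover gives
$$-\Delta_\Sigma G-C_0|\nabla G|\geq C_1(G-1)-\eps/3,\qquad\{G\geq2\}\subset O.$$
Replace $w'$ by $w'+\frac12\log G$. This adds to $S_\Sigma(w')$ the quantity
$$-\frac{\Delta_\Sigma G}{G}+\frac34|\nabla\log G|^2-\langle\nabla w+\nabla\log\varphi,\nabla\log G\rangle .$$
We control the cross term by
$$|\nabla\log\varphi|\,|\nabla\log G|\leq\left(|\nabla\log\varphi|-sM\right)_+^2+\tfrac14|\nabla\log G|^2+sM|\nabla\log G| .$$
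Take $C_0=sM+\sup|\nabla w|$. We see that the last term of (\ref{LEAF}) can be
exchanged for
\begin{equation}\label{GAIN}
\tfrac12|\nabla\log G|^2+C_1(G-1)/G-\eps/3 .
\end{equation}

Let $\varrho$ be the distance from $\{G\leq3\}$ in $\Sigma\cap\{r<5\}$,
measured in the metric $G\,g$. On $B(x_j,2\delta_j)$ we have
$G\geq c\delta_j^{-3}$. So reaching $B(x_j,\delta_j)$ takes length at least
$c'\delta_j^{-1/2}$, which we may assume exceeds $32$. Therefore
$$N'=\Sigma\cap\{r<5,\ \varrho<32\}$$
has compact closure in the smooth hypersurface $\Sigma$. It contains all the
zeros of $\Phi'$ in $\Sigma\cap\{r<5\}$. On $N'$ put
$$Z_2=G^{1/2}\,\chi_0(G)\,(1-\varrho/32)^{-2},$$
where $\chi_0$ is a cutoff equal to $0$ for $G\leq2$ and to $1$ for $G\geq3$.
Then
\begin{align*}
2|\nabla Z_2|&\leq Z_2|\nabla\log G|+\tfrac18Z_2^2+C|\nabla\log G|\\
&\leq\tfrac78Z_2^2+\tfrac12|\nabla\log G|^2+C',
\end{align*}
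and $2Z_2\Theta\leq\frac18Z_2^2+8\Theta^2$. So on $\{G\geq2\}$, the expression
(\ref{SHIELD}) for $Z_2$ is at least $-\frac12|\nabla\log G|^2-C''$, where
$C''$ does not depend on the cover. Choosing $C_1\geq2C''$, this is absorbed by
(\ref{GAIN}).

At infinity in $N'$ we have $Z\to\infty$ and $|\nabla Z|=O(Z^{3/2})$. So
$\Phi'+Z\omega''$ is a potential on $N'$ with values in $X^{k-1}_{s'}$.

\Step{Step 8: Conclusion.}
By (\ref{WEIGHT}), the hypotheses of the proposition hold on $N'$ in dimension
$k-1$, with $V'=(V_2+\eps)_+$ on $\{r\leq1\}$ and $V'=0$ elsewhere. We have
$1/\mu_*\leq\kappa\varphi+1/M$. By induction, (\ref{FATOU}) and (ii),
$$|B^{k-1}|\left(\frac{s'}{\kappa'}\right)^{k-1}\leq\int_{\Sigma\cap\{r\leq1\}}f^+\left(\kappa\varphi+\frac1M\right)\leq\kappa\,m'(\tau)+\frac CM .$$
This holds for almost every $\tau\in I$. Since $\kappa'\leq\kappa$, integration
gives
$$\int f^+\geq\frac{|B^{k-1}|}{\kappa^k}\int_I(s^2-\tau^2)^{(k-1)/2}\,d\tau-\frac{2sC}{M}.$$
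Let $M\to\infty$, then $\eps\to0$, and let $I$ exhaust $(-s,s)$. The right side
tends to $|B^k|(s/\kappa)^k$.
\Endproof

\section{A Riemannian polytope carries a potential.}\label{SEC_START}

We now prove Proposition \ref{START}. The potential will be a weighted sum of
the normals of $P$, as in Brendle's smoothing of the Gauss map \cite{BRE};
compare also \cite{BI}. Near faces of codimension three or more, two facets can
come close without sharing a ridge, and we have no information about their
angle. So we first deform the normals until they coincide near such faces.

We repeatedly use an elementary fact about a fixed polytope. A point within a
small distance $d$ of several faces is within $Cd$ of their intersection, and
that intersection is non-empty.

Let $d_i$ be the $g$-distance to the hyperplane of $F_i$. Extend $\nu_i$ as
$-\nabla d_i$ and $H_i$ as $-\Delta d_i$. Extend $\bv_1$, if it is not
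constant, so that it is constant along normal geodesics. Fix $\delta>0$.

\Step{Contracting the normals.}
Let $F$ be a face of dimension $j\leq n-3$. The cell $\sigma_F$ lies in an open
hemisphere centered at some point $c_F\in\sigma_F$. For $0\leq t\leq1$, moving
each point a fraction $t$ of the way to $c_F$ defines a 1-Lipschitz map
$C_{F,t}:\sigma_F\to\sigma_F$. Choose small radii
$$\rho_0\gg\rho_0'\gg\rho_1\gg\rho_1'\gg\dots\gg\rho_{n-3}'\gg\ell .$$
Let $t_F$ be a logarithmic cutoff, equal to $1$ within distance $\rho_j'$ of
$F$ and to $0$ beyond distance $\rho_j$, with
$|\nabla t_F|\leq\delta/\dist(\cdot,F)$. Call $F_i$ {\it active} at $x\in K$ if
$d_i(x)<\ell$.

Given $x$, run through the dimensions $j=0,1,\dots,n-3$ and list the $j$-faces
with $t_F(x)>0$. Stop after the first dimension in which some $t_F(x)=1$. By
the elementary fact and the choice of radii, the listed faces form a chain
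$F^1\subset\dots\subset F^p$, possibly empty, and every active facet contains
$F^p$. For active $F_i$ put
$$\tilde\bv_i(x)=C_{F^1,\,t_{F^1}(x)}\circ\dots\circ C_{F^p,\,t_{F^p}(x)}\,(\bv_i(x)).$$
Since $C_{F,1}$ is constant, stopping early causes no discontinuity, and
$\tilde\bv_i$ is Lipschitz. It has the following properties.
\begin{itemize}
\item At each $x$, the active $\tilde\bv_i$ and $\bv_i$ all lie in one cell of
$Y_P$.
\item Either all the active $\tilde\bv_i$ coincide, or exactly two facets are
active, they share a ridge, and
$\langle\tilde\bv_i,\tilde\bv_j\rangle\geq\langle\bv_i,\bv_j\rangle$.
\item $\|d\tilde\bv_i\|\leq\|d\bv_i\|+C\delta\,\Xi$, where
$\Xi=\sum_{\dim F\leq n-3}1/\max(\dist(\cdot,F),\ell)$.
\end{itemize}

\Step{The potential.}
Let $\alpha$ be a smooth convex function on $(0,\infty)$ that vanishes on
$[1,\infty)$ and equals $-A\log t$ plus a constant near $t=0$. On the interior
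$N$ of $K$ define
$$w=-\sum_i\alpha(d_i/\ell),\qquad a_i=-\alpha'(d_i/\ell)/\ell,\qquad
\Phi=\sum_ia_i\tilde\bv_i\in X_P .$$
The cones over the cells contain no lines, so $|\Phi|\geq c\sum a_i$ with $c$
depending only on $P$. Hence $\Phi$ is proper. If $A$ is large, then
$\|d\Phi\|/|\Phi|^2\leq1/5$ near infinity.

The straight-line homotopy from $\Phi$ to $\sum a_i\bv_i$, with the original
constant normals, is proper. Choose a face-preserving homeomorphism
$\partial K\to\partial P$, and view $P$ in the projective model with the origin
in its interior. For $x$ near $\partial K$, the spatial part of
$\sum a_i\bv_i$ has positive scalar product with the corresponding point of
$\partial P$. So $\Phi$ has degree $\pm1$, and it is a potential.

\Step{The operator inequality.}
We have $\nabla w=-\sum a_i\nu_i$, and
$$-\Delta w=\sum_i|\nabla a_i|+\sum_ia_iH_i,\qquad
\|d\Phi\|\leq\sum_i|\nabla a_i|+\sum_ia_i\|d\tilde\bv_i\| .$$
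Therefore $S(w)+|\Phi|^2-2\|d\Phi\|$ is at least
$$\Scal+2\sum_ia_i\left(H_i-\|d\tilde\bv_i\|\right)+\sum_{i\neq j}a_ia_j\left(\langle\tilde\bv_i,\tilde\bv_j\rangle-g(\nu_i,\nu_j)\right).$$
In the last sum, a bracket is non-negative if the two normals coincide.
Otherwise the point lies within $C(d_i+d_j)$ of the ridge $F_i\cap F_j$, and by
hypothesis the bracket is at least $-C(d_i+d_j)$. Since $a_id_i$ is bounded, we
conclude that
$$S(w)+|\Phi|^2-2\|d\Phi\|\geq\Scal+\sum_ia_ie_i,\qquad
e_i=2\left(H_i-\|d\bv_i\|\right)-C\delta\,\Xi-C{\bf 1}_\Omega .$$
Here $\Omega$ is the set where at least two facets are active, and $C$ does not
depend on $\delta$ or $\ell$.

The function $e^{-\alpha(t/\ell)}$ is the distribution function of a
probability measure on $(0,\ell)$. Choose numbers $t_i$ independently with this
law, and let $K_t=\{x\in K: d_i>t_i\mbox{ for all }i\}$. Then $e^w\,d\Vol$ is
the average of the volume measures of the $K_t$. Likewise $a_ie^w\,d\Vol$ is
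the average of the area measures of their faces $F_{i,t}\subset\{d_i=t_i\}$. By
(\ref{WEIGHT}), $\cL_\Phi+V+\eps\geq0$ will follow if, for all $t$ and $u$,
\begin{equation}\label{KT}
\int_{K_t}4|\nabla u|^2+(\Scal+V+\eps)u^2+\sum_i\int_{F_{i,t}}e_iu^2\geq0 .
\end{equation}

The radial field from an interior point of $K$ is uniformly transverse to
$\partial K_t$. So the $K_t$ are uniformly Lipschitz domains, with uniform
extension and trace theorems. Apply the divergence theorem to this field
multiplied by $\Xi u^2$, and then Hardy's inequality for affine subspaces of
codimension at least three. This gives
$$\int_{\partial K_t}\Xi u^2\leq C\int_{K_t}\left(|\nabla u|^2+u^2+\Xi^2u^2\right)\leq C\|u\|^2_{H^1}.$$
Traces lie in $L^p$ for some $p>2$, and the area of $\Omega\cap\partial K_t$
tends to zero with $\ell$. So the last two terms of $e_i$ contribute at most
$(C\delta+o(1))\|u\|_{H^1}^2$ in absolute value.

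Suppose that (\ref{KT}) failed along a sequence with $\delta,\ell\to0$, for
functions of unit $L^2$ norm. These functions would be bounded in $H^1$. A
subsequence of their extensions would converge weakly in $H^1$, with
convergence of the $L^2$ norms and the boundary integrals. For the limit, the
left side of (\ref{FORM}) would be at most $-\eps$, a contradiction.

Hence $c(P)\leq\int_K((V+\eps)/(n(n-1)))^{n/2}$ for every $\eps>0$. This proves
Proposition \ref{START}, and with it Theorem \ref{MAIN}.
\Endproof

\section{Equality holds only for congruent polytopes.}\label{SEC_EQ}

The inequality in Theorem \ref{STOKER} is a special case of Theorem \ref{MAIN}.
To treat equality, we show that any discrepancy in the angles of $K$, or in the
angles of its facets, would allow us to lower the cost. In this section angles
are exterior, so the hypothesis reads $\theta^K\geq\theta^P$ on each ridge.

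For a facet $F_1$ and a face $E\subset F_1$ of codimension three, let
$\phi^K$ and $\phi^P$ be the exterior dihedral angles of $F_1$ along $E$ in the
two polytopes. The angle $\phi^P$ is also the angle of the spherical polygon
$\sigma_E$ at its vertex $\bv_1$.

\begin{lem}\label{EQUAL}
If $\theta^K\geq\theta^P$ and $\Vol(K)=\Vol(P)$, then $\theta^K=\theta^P$ on
every ridge, and $\phi^K\leq\phi^P$ for every pair $E\subset F_1$.
\end{lem}

\Proof
Suppose that one of the conclusions fails. We first choose a smooth function
$\chi\geq0$ on a facet $F_1$ of $K$, and a smooth function $\chi_1\geq0$ with
compact support in the relative interiors of its ridges, such that
\begin{equation}\label{PROFIT}
D:=\int_{\partial F_1}\chi_1-\int_{F_1}|\nabla\chi|>0 .
\end{equation}
If $\theta^K>\theta^P$ on a ridge of $F_1$, take $\chi=0$ and any
$\chi_1\not\equiv0$ supported in that ridge.

If instead $\phi^K>\phi^P$, work near an interior point of $E$. There $F_1$ is
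nearly isometric to the product of $\RR^{n-3}$ and a planar wedge of angle
$\pi-\phi^K$. On the wedge, a decreasing compactly supported function $\chi$ of
the coordinate along the bisector satisfies
$\int|\nabla\chi|=\cos(\phi^K/2)\int_\partial\chi$. Scale such a function down,
and multiply it by a much wider bump function in the directions along $E$. We
obtain $\chi$ with small support and
$$\int_{F_1}|\nabla\chi|<\cos(\phi^P/2)\int_{\partial F_1}\chi .$$
Then choose $\chi_1$ satisfying (\ref{PROFIT}), with
$\chi_1<\cos(\phi^P/2)\chi$ on its support. In this case we also replace
$\bv_1$ by $\cos(t\chi)\bv_1+\sin(t\chi){\bf u}$, where $t>0$ is small and
${\bf u}$ is the unit vector bisecting the angle of $\sigma_E$ at $\bv_1$. Then
$\|d\bv_1\|=t|\nabla\chi|$. The distance from $\bv_1$ to each adjacent vertex
of $\sigma_E$ drops by $t\chi\cos(\phi^P/2)+O(t^2\chi^2)$.

In both cases we now bend $F_1$. Choose a vector field that vanishes on all the
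other facets and near the faces of codimension three, and whose normal
component $\psi$ on $F_1$ has outward conormal derivative $-\chi_1$ along
$\partial F_1$. We can take it to vanish near the part of $\partial F_1$
outside a small neighborhood of the support of $\chi_1$, and to vanish to
second order on $\partial F_1$ outside that support. Let $g_t$ be the pullback
of the hyperbolic metric by its flow.

The metric $g_t$ has $\Scal=-n(n-1)$, and its facets other than $F_1$ are
totally geodesic. Up to $O(t^2)$, the exterior angles along $\partial F_1$ drop
by $t\chi_1$, and they are unchanged off the support of $\chi_1$. So the angle
hypothesis of Proposition \ref{START} holds for small $t$. Also, up to
$O(t^2)$,
$$H_1=t\left(-\Delta\psi+(n-1)\psi\right),\qquad\Vol(K,g_t)=\Vol(K)+t\int_{F_1}\psi .$$

Take the constant function $V=n(n-1)-at$. At $t=0$ the form (\ref{FORM}) is the
Neumann form, whose lowest eigenvalue $0$ is simple, with constant
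eigenfunction. So for small $t$ its lowest eigenvalue is $t(a_0-a)+O(t^2)$,
where
$$a_0=\frac{2}{\Vol(K)}\left(D+(n-1)\int_{F_1}\psi\right).$$
For $a<a_0$ and small $t$, Theorem \ref{COST} and Proposition \ref{START} give
\begin{align*}
\Vol(P)&\leq\left(1-\frac{at}{n(n-1)}\right)^{n/2}\Vol(K,g_t)\\
&=\Vol(K)+t\left(\int_{F_1}\psi-\frac{a\Vol(K)}{2(n-1)}\right)+O(t^2).
\end{align*}
As $a\to a_0$ the coefficient of $t$ tends to $-D/(n-1)<0$. This contradicts
$\Vol(K)=\Vol(P)$.
\Endproof

\noindent{\bf Proof of Theorem \ref{STOKER}:}
Suppose that $\Vol(K)=\Vol(P)$. By Lemma \ref{EQUAL} the dihedral angles of $K$
and $P$ agree. So we may apply the lemma again with $K$ and $P$ exchanged, and
we find that $\phi^K=\phi^P$ for every pair $E\subset F_1$. That is,
corresponding facets have equal dihedral angles.

We finish by induction on $n$. If $n=3$, then $K$ and $P$ have the same
dihedral angles and the same face angles. So the combinatorial equivalence
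induces an isometry of their polar duals. By the uniqueness theorem of Rivin
and Hodgson \cite{RH}, such an isometry comes from an isometry of $\HH^3$
taking $K$ to $P$.

If $n\geq4$, corresponding facets are congruent by induction, through
isometries that induce the given equivalence. Extend one of them to an isometry
of $\HH^n$ that matches the inner sides of the two facets. Because the dihedral
angles agree, it also matches every adjacent facet, and hence all the facets.
\Endproof

\begin{thebibliography}{99}
\small

\bibitem{AST} I. Agol, P. Storm, and W. Thurston. Lower bounds on volumes of
hyperbolic Haken 3-manifolds. {\em J. Amer. Math. Soc.}, 20:1053--1077, 2007.

\bibitem{AND} E. M. Andreev. On convex polyhedra in Lobachevskii spaces.
{\em Math. USSR Sbornik}, 10:413--440, 1970.

\bibitem{BAO} X. Bao and F. Bonahon. Hyperideal polyhedra in hyperbolic
3-space. {\em Bull. Soc. Math. France}, 130:457--491, 2002.

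\bibitem{BEL} G. Belletti. The volume conjecture for polyhedra implies the
Stoker conjecture. {\em Geom. Dedicata}, 217:77, 2023.

\bibitem{BCG} G. Besson, G. Courtois, and S. Gallot. Entropies et rigidit\'es
des espaces localement sym\'etriques de courbure strictement n\'egative.
{\em Geom. Funct. Anal.}, 5:731--799, 1995.

\bibitem{BI} Y. Bi. Dihedral rigidity for convex polytopes by smooth
approximation. arXiv:2608.06320.

\bibitem{BRE} S. Brendle. Scalar curvature rigidity of convex polytopes.
{\em Invent. Math.}, 235:669--708, 2024.

\bibitem{BW} S. Brendle and Y. Wang. A dimension descent scheme for the
positive mass theorem in arbitrary dimension. Preprint, 2026.

\bibitem{BH} M. Bridson and A. Haefliger. {\em Metric spaces of non-positive
curvature}. Springer, 1999.

\bibitem{CZ} S. Cecchini and R. Zeidler. Scalar and mean curvature comparison
via the Dirac operator. {\em Geom. Topol.}, 28:1167--1212, 2024.

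\bibitem{CD} R. Charney and M. Davis. The polar dual of a convex polyhedral set
in hyperbolic space. {\em Michigan Math. J.}, 42:479--510, 1995.

\bibitem{GRO1} M. Gromov. Dirac and Plateau billiards in domains with corners.
{\em Cent. Eur. J. Math.}, 12:1109--1156, 2014.

\bibitem{GRO2} M. Gromov. Four lectures on scalar curvature. arXiv:1908.10612.

\bibitem{KL} B. Kleiner and J. Lott. Geometrization of three-dimensional
orbifolds via Ricci flow. {\em Ast\'erisque}, 365:101--177, 2014.

\bibitem{KNO} H. Knothe. Contributions to the theory of convex bodies.
{\em Michigan Math. J.}, 4:39--52, 1957.

\bibitem{LUY} M. Lesourd, R. Unger, and S.-T. Yau. The positive mass theorem
with arbitrary ends. {\em J. Differential Geom.}, 128:257--293, 2024.

\bibitem{LI1} C. Li. A polyhedron comparison theorem for 3-manifolds with
positive scalar curvature. {\em Invent. Math.}, 219:1--37, 2020.

\bibitem{LI2} C. Li. Dihedral rigidity of parabolic polyhedrons in hyperbolic
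spaces. {\em SIGMA}, 16:099, 2020.

\bibitem{LS} L. Lov\'asz and M. Simonovits. Random walks in a convex body and
an improved volume algorithm. {\em Random Structures Algorithms}, 4:359--412,
1993.

\bibitem{MAG} F. Maggi. {\em Sets of finite perimeter and geometric variational
problems}. Cambridge University Press, 2012.

\bibitem{MM} R. Mazzeo and G. Montcouquiol. Infinitesimal rigidity of
cone-manifolds and the Stoker problem for hyperbolic and Euclidean polyhedra.
{\em J. Differential Geom.}, 87:525--576, 2011.

\bibitem{MON} G. Montcouquiol. Deformations of hyperbolic convex polyhedra and
3-cone-manifolds. arXiv:0903.4743.

\bibitem{MOR} F. Morgan. Regularity of isoperimetric hypersurfaces in
Riemannian manifolds. {\em Trans. Amer. Math. Soc.}, 355:5041--5052, 2003.

\bibitem{RIV} I. Rivin. A characterization of ideal polyhedra in hyperbolic
3-space. {\em Ann. of Math.}, 143:51--70, 1996.

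\bibitem{RH} I. Rivin and C. D. Hodgson. A characterization of compact convex
polyhedra in hyperbolic 3-space. {\em Invent. Math.}, 111:77--111, 1993.

\bibitem{RHD} R. K. W. Roeder, J. H. Hubbard, and W. D. Dunbar. Andreev's
Theorem on hyperbolic polyhedra. {\em Ann. Inst. Fourier}, 57:825--882, 2007.

\bibitem{SCH} J.-M. Schlenker. Dihedral angles of convex polyhedra.
{\em Discrete Comput. Geom.}, 23:409--417, 2000.

\bibitem{SCO} R. Schoen. Variational theory for the total scalar curvature
functional for Riemannian metrics and related topics. In {\em Lecture Notes in
Math.} 1365, pages 120--154. Springer, 1989.

\bibitem{SY1} R. Schoen and S.-T. Yau. On the structure of manifolds with
positive scalar curvature. {\em Manuscripta Math.}, 28:159--183, 1979.

\bibitem{SY2} R. Schoen and S.-T. Yau. Positive scalar curvature and minimal
hypersurface singularities. arXiv:1704.05490.

\bibitem{STO} J. J. Stoker. Geometrical problems concerning polyhedra in the
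large. {\em Comm. Pure Appl. Math.}, 21:119--168, 1968.

\bibitem{WX} J. Wang and Z. Xie. On Gromov's flat corner domination conjecture
and Stoker's conjecture. Preprint, 2022.

\bibitem{WXY} J. Wang, Z. Xie, and G. Yu. Gromov's dihedral rigidity conjecture
in dimension three. arXiv:2606.30130.

\bibitem{WEI} H. Weiss. The deformation theory of hyperbolic cone-3-manifolds
with cone-angles less than $2\pi$. {\em Geom. Topol.}, 17:329--367, 2013.

\bibitem{WIN} M. Winter. A short polyhedral proof of the infinitesimal Stoker
conjecture. arXiv:2609.14645.

\end{thebibliography}
\end{document}
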